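\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tm}{T_{\max}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[2]{\left\Vert #1\right\Vert_{#2}}
\newcommand{\ps}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notations}{Notations}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Stable collapse for the thin-film (LLG) equation]{Stable finite-time collapse of vortex-antivortex pairs for the thin-film Landau-Lifshitz-Gilbert equation}
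\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional Landau-Lifshitz-Gilbert equation for a film whose energy consists of exchange, anisotropy, Zeeman and nonlocal stray field terms, and whose ground state is non-degenerate and not normal to the film. We show that a smooth solution of degree $N$ and energy at most $4\pi(|N|+2)$ blows up in finite time if and only if $N\neq0$. No symmetry is assumed, and the damping and the strength of the stray field are arbitrary positive numbers. In particular, below this threshold a vortex and an antivortex of opposite polarities annihilate in finite time, and blow-up is stable under perturbations which are small in the energy norm. This contrasts with the pure exchange equation, for which blow-up is expected to be unstable.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

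\subsection{Thin-film energy and vortex-antivortex pairs}

In a soft ferromagnetic film, the magnetization is nearly parallel to the film, except in the cores of vortices and antivortices, where it points up or down. A vortex and an antivortex with opposite polarities form a localized texture of degree $\pm1$, which cannot disappear continuously. In simulations it disappears nevertheless, with a sudden release of energy that Hertel and Schneider called an \emph{exchange explosion}~\cite{HS}. Tretiakov and Tchernyshyov~\cite{TT} identified this event as the loss of one unit of degree. Komineas~\cite{Kom} described it in a two-dimensional model, formally and numerically: under the effect of damping the pair shrinks, and it ends as a singular point. The same process underlies the switching of vortex cores. The question we address is whether the continuum equation really produces this singularity in finite time, and whether it does so for all nearby data.

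The magnetization is a map $m:\R^2\to\Sp^2\subset\R^3$ which tends to a ground state $e\in\Sp^2$ at infinity. We write $w=m-e$ throughout, and set
\[
H^s_e:=\big\{m:\R^2\to\Sp^2 : m-e\in H^s(\R^2,\R^3)\big\}.
\]
With $\dv m=\partial_1m_1+\partial_2m_2$, the energy of $m\in H^1_e$ is
\begin{equation}\label{energy}
E(m):=\frac12\int_{\R^2}|\nabla m|^2+\frac12\int_{\R^2}Bw\cdot w+\frac\delta2\int_{\R^2}\big||\nabla|^{-1/2}\dv m\big|^2 .
\end{equation}
The last term is the usual thin-film form of the stray field energy of the volume charges, see~\cite{DKMO,CIM}. Our standing assumptions are the following.
\begin{enumerate}
\item[i)] $\delta>0$ and $e\neq\pm e_3$, where $e_3$ is the normal to the film.
\item[ii)] $B$ is a symmetric non-negative $3\times3$ matrix, positive definite on $e^\perp$.
\end{enumerate}
The basic example is $e=e_1$ and $Bw\cdot w=m_3^2+\kappa m_2^2+h|m-e_1|^2$, with $\kappa,h\geq0$ not both zero. It describes an easy-plane film with an in-plane anisotropy or an in-plane applied field, however weak. More generally, every polynomial of degree two with a non-degenerate global minimum on $\Sp^2$ at $e$ agrees on $\Sp^2$, up to a constant, with such a potential.

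The degree of $m$ is
\[
\deg m:=\frac1{4\pi}\int_{\R^2}\omega(m),\qquad \omega(m):=m\cdot(\partial_1m\times\partial_2m).
\]
One has $E(m)\geq4\pi|\deg m|$. The exchange energy alone attains this bound at rational maps~\cite{BP}. Truncating such a map and shrinking it shows that the infimum of $E$ in degree $N$ is $4\pi|N|$.

\subsection{The Landau-Lifshitz-Gilbert flow}

Let $S$ be the Fourier multiplier with symbol $\xi\otimes\xi/|\xi|$, where $\xi=(\xi_1,\xi_2,0)$, and put
\[
A:=\delta S+B,\qquad L:=-\Delta+A,\qquad \T(m):=m\times Lw.
\]
Thus $E(m)=\frac12\ps{Lw}{w}$, and $\T(m)$ is the torque. Given $\alpha>0$ and $\beta\in\R$, the Landau-Lifshitz-Gilbert equation reads
\begin{equation}\label{llg}\tag{LLG}
\partial_tm=\beta\,\T(m)+\alpha\,m\times\T(m).
\end{equation}
The local theory is classical, and is not affected by the nonlocal term. We recall the proof in Appendix~\ref{app}.

\begin{thm}\label{thm:lwp}
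Every $m_0\in H^5_e$ generates a unique maximal solution of~\eqref{llg} with $m-e\in C([0,\Tm),H^5)\cap C^1([0,\Tm),H^3)$. Its degree is constant, and
\begin{equation}\label{diss}
\frac{d}{dt}E(m)=-\alpha\norm{\T(m)}{L^2}^2 .
\end{equation}
If $\Tm<\infty$, then $\int_0^{\Tm}\norm{\nabla m}{L^4}^4dt=\infty$. Finally, there exist $c_0,C_0>0$ such that, if $\norm{m_0-e}{H^5}\leq c_0$, then $\Tm>1$ and
\begin{equation}\label{smalldata}
\norm{m(t)-e}{H^5}\leq \exp(C_0t)\norm{m_0-e}{H^5}\quad\text{for }0\leq t\leq1.
\end{equation}
\end{thm}

\subsection{Main result: stable finite-time collapse}

The known blow-up results concern the exchange energy alone, that is $A=0$. Singularities in dimensions three and four were obtained by Ding and Wang~\cite{DW}. Dimension two is energy critical, and a singularity is then due to the concentration of harmonic spheres~\cite{Struwe,GH,Harpes}. For the harmonic map flow ($\beta=0$), examples go back to Chang, Ding and Ye~\cite{CDY}. Rapha\"el and Schweyer~\cite{RS} proved stability of blow-up within the corotational class, and D\'avila, del Pino and Wei~\cite{DPW} obtained stability of codimension one without symmetry. For $\beta\neq0$, blow-up solutions were constructed by Xu and Zhao~\cite{XZ} in the equivariant class, and by Wei, Zhang and Zhou~\cite{WZZ} without symmetry.

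None of these two-dimensional singularities is expected to survive a general perturbation. The analysis of van den Berg and Williams~\cite{BW} predicts that a slightly misaligned bubble rotates and expands again, so that blow-up has codimension one. Stability is listed as an open question in~\cite{WZZ}. To our knowledge, no open set of blow-up data was known for a two-dimensional Landau-Lifshitz-Gilbert equation with values in $\Sp^2$, and no blow-up solution was known for the energy~\eqref{energy}.

We show that the stray field changes the picture, although it is of lower order. Below the energy needed to create two additional bubbles of opposite degrees, the degree alone decides whether the solution is global.

\begin{thm}\label{thm:main}
Let $m_0\in H^5_e$ have degree $N$, and assume that
\[
E(m_0)\leq4\pi(|N|+2).
\]
\begin{enumerate}
\item If $N\neq0$, then $\Tm<\infty$. As $t\to\Tm$, $m(t)$ converges in $L^2$ and weakly in $H^1$ to some $m_*\in H^1_e$, and there is an integer $1\leq k\leq|N|$ such that
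\[
\deg m_*=N-k\operatorname{sgn}N,\qquad \lim_{t\to\Tm}E(m(t))=E(m_*)+4\pi k .
\]
\item If $N=0$, then $\Tm=\infty$ and $m(t)\to e$ in $H^1$ as $t\to\infty$.
\end{enumerate}
\end{thm}

For each $N\neq0$, the conditions $\deg m_0=N$ and $E(m_0)<4\pi(|N|+2)$ define a non-empty subset of $H^5_e$ which is open for the $H^1$ distance. Blow-up is therefore stable in the energy norm. For $|N|=1$, every pair of energy at most $12\pi$ annihilates in finite time, and releases exactly $4\pi$ at that time. Part (2) is the easier one. Its analogue for $A=0$, global existence in degree zero below $8\pi$, is due to Chung and Han~\cite{CH}.

Part (1) rests on a bound for the lifespan of almost minimizing data.

\begin{thm}\label{thm:small}
For every $N\neq0$ there exists $\eps_*>0$ such that, if $m_0\in H^5_e$ has degree $N$ and $E(m_0)\leq4\pi|N|+\eps_*$, then
\[
\Tm\leq 8\big(E(m_0)-4\pi|N|\big)^{1/10}.
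\]
\end{thm}

\begin{rem}\label{rem:zero}
Both theorems are false for $\delta=0$. Identify $\R^2$ and $e^\perp$ with $\C$, multiplication by $i$ on $e^\perp$ being $e\times\cdot$, and let $\Pi$ be the orthogonal projection onto $e^\perp$. Consider the stereographic coordinate $\zeta=\Pi m/(1+e\cdot m)$. If $\delta=0$ and $B=hI$, then
\[
\zeta(t,x)=a\exp\big((i\beta-\alpha)ht\big)\,x^{-N},\qquad N\geq2,\quad a\neq0,
\]
is a global solution of degree $N$, whose energy tends to $4\pi N$ as $a\to0$. It concentrates only as $t\to\infty$. The absence of equilibria therefore does not imply blow-up in finite time, and the whole difficulty is to exclude concentration in infinite time.
\end{rem}

\begin{rem}
Our results concern the reduced energy~\eqref{energy}, and not the three-dimensional film. They do not decide the conjecture of~\cite{BW} for $A=0$. We do not determine the blow-up rate, and we do not claim that the exponent $1/10$ or the threshold $4\pi(|N|+2)$ is optimal.
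\end{rem}

Let us describe the proof. A bubble of size $\lambda$ has stray field energy of order $\delta\lambda$, with a positive coefficient for every orientation. It thus feels an inward force which does not vanish with $\lambda$. However, the energy and the dissipation of a very small bubble can be hidden by those of the surrounding spin waves, so that~\eqref{diss} alone says little. We subtract these waves by comparing $m$ with a small smooth solution $n$. The key estimate, Proposition~\ref{prop:gap}, is
\[
\lambda\leq\norm{\T(m)-\T(n)}{L^2}^8 .
\]
It makes the energy of $m-n$ a Lyapunov functional. We then improve the choice of $n$ along a sequence of time intervals of summable lengths, and $\lambda$ tends to zero along this sequence.

Several ingredients come from earlier work. We regard $m-n$ as an $\R^3$-valued perturbation, and expand both the energy and its dissipation, as in the stability proofs of C\^ote and Ignat~\cite{CI} and of Berthoumieu and C\^ote~\cite{BC}. The energy of the difference of two solutions is used for weak-strong uniqueness in~\cite{DS,DIP}. Proposition~\ref{prop:gap} is in the spirit of Topping's repulsion estimates~\cite{Top1}, the stray field playing the part of a body map of the opposite orientation. Lower bounds on the tension were used to force singularities, for specially designed targets, in~\cite{Top2,RR}.

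Section~\ref{sec:energy} contains the estimates on a single map. Section~\ref{sec:control} deals with the difference $m-n$, and the theorems are proved in Section~\ref{sec:proofs}.

\begin{notations}
The reflection $m_3\mapsto-m_3$ changes the signs of $N$ and $\beta$ and preserves the class of energies above, so we assume $N\geq0$. We set
\[
F(m):=E(m)-4\pi N,\qquad \M:=\{m\in H^5_e:\deg m=N,\ F(m)\leq8\pi\}.
\]
We write $\norm{\cdot}{r}$ for the norm of $L^r(\R^2)$, $\ps{\cdot}{\cdot}$ for the $L^2$ pairing, $\Ball(x,r)$ for discs, and $P_m$ for the orthogonal projection onto $m^\perp$. Repeated indices $j\in\{1,2\}$ are summed. The constants in $\lesssim$ depend only on $\alpha,\beta,\delta,B,e$ and $N$. Since $S$ is a combination of derivatives and Riesz transforms, $A$ maps $W^{1,r}$ to $L^r$ for $1<r<\infty$. We use the Gagliardo-Nirenberg inequality $\norm{f}{2r}^2\lesssim\norm{f}{r}\norm{\nabla f}{2}$ for $r=2$ and $r=16$, and its localized form
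\begin{equation}\label{lions}
\norm{f}{4}^4\lesssim\sup_{x\in\R^2}\norm{f}{L^2(\Ball(x,1))}^2\,\norm{f}{H^1}^2 .
\end{equation}
\end{notations}

\section{Energy estimates}\label{sec:energy}

\subsection{Expansion of the energy}

We introduce the Cauchy-Riemann defect and the tension field
\[
q(m):=\partial_1m+m\times\partial_2m,\qquad \tau(m):=\Delta m+|\nabla m|^2m .
\]
Both are orthogonal to $m$. Since $|q|^2=|\nabla m|^2-2\omega$ and $m\times\T(m)=-P_mLw$, we have
\begin{align}
E(m)-4\pi\deg m&=\tfrac12\norm{q(m)}{2}^2+\tfrac12\ps{Aw}{w},\label{bogo}\\
\tau(m)&=m\times\T(m)+P_mAw.\label{tau}
\end{align}

\begin{lem}\label{lem:mass}
For $m\in H^1_e$, we have $\norm{w}{2}^2\lesssim(1+\norm{\nabla w}{2}^2)\ps{Bw}{w}$. In particular, for $m\in\M$,
\begin{equation}\label{basic}
\norm{w}{H^1}\lesssim1,\qquad \norm{w}{2}^2+\norm{q(m)}{2}^2\lesssim F(m).
\end{equation}
\end{lem}

\begin{proof}
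Since $e\cdot w=-|w|^2/2$, there is $\eta_0>0$ such that $|w|^2\lesssim Bw\cdot w$ where $|w|\leq\eta_0$. Let $\psi$ be a Lipschitz function of $|w|$, equal to $0$ for $|w|\leq\eta_0/2$ and to $1$ for $|w|\geq\eta_0$. By the Sobolev inequality,
\begin{align*}
|\{|w|\geq\eta_0\}|\leq\norm{\psi}{2}^2\lesssim\norm{\nabla\psi}{1}^2&\lesssim\norm{\nabla w}{2}^2\,|\{\eta_0/2\leq|w|\leq\eta_0\}|\\
&\lesssim\norm{\nabla w}{2}^2\ps{Bw}{w}.
\end{align*}
As $|w|\leq2$, this proves the first claim. Then~\eqref{basic} follows from~\eqref{bogo}.
\end{proof}

The next lemma gives the equation for $q$ in divergence form, together with the classical Bochner inequality (see~\cite{Top1,SW} for the role of $q$ in the harmonic map flow).

\begin{lem}\label{lem:q}
For $m\in H^2_e$ and $q=q(m)$,
\begin{equation}\label{eqq}
\partial_1q-\partial_2(m\times q)=\tau(m)-|q|^2m .
\end{equation}
If $m\in H^5_e$, then
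\begin{equation}\label{bochner}
\norm{\nabla|q|}{2}^2\leq\norm{\tau(m)}{2}^2+\tfrac14\norm{q}{4}^4 .
\end{equation}
In particular, if $m\in\M$, $\norm{\T(m)}{2}\leq1$ and $F(m)$ is small enough, then
\begin{equation}\label{qbound}
\norm{\nabla|q|}{2}+\norm{q}{4}\lesssim1 .
\end{equation}
\end{lem}

\begin{proof}
We have $m\times q=m\times\partial_1m-\partial_2m$. The left-hand side of~\eqref{eqq} is therefore $\Delta m+2\partial_1m\times\partial_2m=\Delta m+2\omega m$, which is the right-hand side.

On tangent vector fields, let $\nabla_j=P_m\partial_j$ and $J=m\times\cdot$. Then $J$ commutes with $\nabla_j$, $[\nabla_1,\nabla_2]=-\omega J$, and $\tau=\nabla_1q-J\nabla_2q$. Expanding the square and integrating by parts, we find
\[
\norm{\tau}{2}^2=\norm{\nabla_1q}{2}^2+\norm{\nabla_2q}{2}^2+\int_{\R^2}\omega|q|^2 .
\]
Moreover $|\partial_j|q||\leq|\nabla_jq|$, and $\omega\geq-|q|^2/4$ because $|\nabla m|^2\geq-2\omega$. This gives~\eqref{bochner}. Finally, $\norm{q}{4}^4\lesssim F(m)\norm{\nabla|q|}{2}^2$ can be absorbed when $F(m)$ is small, and $\norm{\tau}{2}\lesssim1$ by~\eqref{tau}.
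\end{proof}

\subsection{Dilations}

Fix $\chi\in C_c^\infty(\Ball(0,2))$ equal to $1$ on $\Ball(0,1)$, and let $X_R(x)=\chi(x/R)\,x$. We denote by $\dot H^{1/2}\cap\dot H^1$ the completion of $C_c^\infty$ for the sum of the two norms. By the Sobolev inequality, it contains every $Y\in L^4$ with $\nabla Y\in L^{4/3}\cap L^2$.

\begin{lem}\label{lem:dil}
For $Y\in\dot H^{1/2}\cap\dot H^1$,
\[
\lim_{R\to\infty}\ps{SY}{X_R\cdot\nabla Y}=-\tfrac12\norm{|\nabla|^{-1/2}\dv Y}{2}^2 .
\]
\end{lem}

\begin{proof}
Only the first two components of $Y$ are involved. A computation in polar coordinates gives
\[
\frac{\xi\otimes\xi}{|\xi|}=\int_{\R^2}(1-\cos(\xi\cdot x))K(x)\,dx,\qquad K(x):=\frac{1}{2\pi|x|^3}\Big(3\frac{x\otimes x}{|x|^2}-I\Big).
\]
Hence, with $[Y]=Y(x)-Y(x')$, we have $\ps{SY}{\tilde Y}=\frac12\iint[Y]\cdot K(x-x')[\tilde Y]$. For $Y\in C_c^\infty$, an integration by parts yields
\[
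\ps{SY}{X_R\cdot\nabla Y}=-\frac14\iint[Y]\cdot K_R(x,x')[Y]\,dx\,dx',
\]
where
\begin{align*}
K_R(x,x')={}&\big(X_R(x)-X_R(x')\big)\cdot\nabla K(x-x')\\
&+\big(\dv X_R(x)+\dv X_R(x')\big)K(x-x').
\end{align*}
Since $|K_R|\lesssim|x-x'|^{-3}$ uniformly in $R$, this identity extends by density to $\dot H^{1/2}\cap\dot H^1$. As $R\to\infty$, $K_R$ tends pointwise to $(-3+4)K(x-x')$. We conclude by dominated convergence.
\end{proof}

We shall use two classical regularity results for maps of finite Dirichlet energy from $\R^2$ to $\Sp^2$. First, a weak solution of $\tau(m)=f\in L^2$ belongs to $W^{2,r}_\loc$ for all $r<2$~\cite{ST}. Then $|\nabla m|^2\in L^2_\loc$, and so $m\in H^2_\loc$. Second, a weakly harmonic map is smooth and extends smoothly to the Riemann sphere~\cite{Helein,SU}.

The first consequence of Lemma~\ref{lem:dil} is an instance of Derrick's scaling argument.

\begin{lem}\label{lem:derrick}
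If $m\in H^1_e$ satisfies $\partial_j(m\times\partial_jm)=m\times Aw$ in the sense of distributions, then $m\equiv e$.
\end{lem}

\begin{proof}
Testing with $m\times\varphi$, we get $\tau(m)=P_mAw\in L^2$, so that $m\in H^2_\loc$. Multiplying by $X_R\cdot\nabla m$ and integrating by parts, we obtain
\[
|\ps{Aw}{X_R\cdot\nabla w}|=|\ps{\Delta m}{X_R\cdot\nabla m}|\lesssim\int_{|x|\geq R}|\nabla m|^2 .
\]
Letting $R\to\infty$ gives $\frac\delta2\ps{Sw}{w}+\ps{Bw}{w}=0$, and Lemma~\ref{lem:mass} concludes.
\end{proof}

The second consequence says that the stray field of a bubble cannot be balanced by a decaying Cauchy-Riemann defect. It is the only place where the hypothesis $e\neq\pm e_3$ is used.

\begin{lem}\label{lem:liouville}
Let $U=e+Y:\R^2\to\Sp^2$ satisfy $Y\in L^4$, $\nabla Y\in L^{4/3}\cap L^2$ and $q(U)=0$. Assume that some $Q\in L^{16}(\R^2,\R^3)$ satisfies $Q\cdot U=0$ and
\begin{equation}\label{limit}
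\partial_1Q-\partial_2(U\times Q)=\delta P_USY
\end{equation}
in the sense of distributions. Then $Y=0$.
\end{lem}

\begin{proof}
From $q(U)=0$ we get $U\times\partial_1U=\partial_2U$ and $U\times\partial_2U=-\partial_1U$. Hence $\partial_j(U\times\partial_jU)=0$, that is, $U$ is weakly harmonic. It thus extends to a holomorphic map of the Riemann sphere, and its coordinate $\zeta$ (see Remark~\ref{rem:zero}) is a rational function of $x\in\C$ vanishing at infinity. Suppose that $Y\neq0$. Then, for some integer $k\geq1$,
\begin{equation}\label{tail}
Y=\re(c\,x^{-k})+O(|x|^{-k-1})\quad\text{as }|x|\to\infty,
\end{equation}
and the expansion can be differentiated. Here $c\in\C^3$ satisfies $c_1^2+c_2^2+c_3^2=0$, and its real and imaginary parts span $e^\perp$.

Let $V=x\cdot\nabla U$. Differentiating $q(U(s\,\cdot))=0$ at $s=1$, we see that $\partial_1V+U\times\partial_2V=-V\times\partial_2U$. This vector is parallel to $U$, hence orthogonal to $Q$. We test~\eqref{limit} with the tangent field $V_R=\chi(\cdot/R)V=X_R\cdot\nabla Y$. Only the terms where a derivative falls on $\chi$ remain. Since $V=O(|x|^{-1})$, we find, for large $R$,
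\begin{align*}
\delta|\ps{SY}{V_R}|&=|\ps{Q}{\partial_1V_R+U\times\partial_2V_R}|\\
&\leq\frac{C_U}{R^2}\int_{R\leq|x|\leq2R}|Q|=O(R^{-1/8}).
\end{align*}
By Lemma~\ref{lem:dil}, $\dv Y=0$. On the other hand, \eqref{tail} gives
\[
\dv Y=-k\re\big((c_1+ic_2)x^{-k-1}\big)+O(|x|^{-k-2}).
\]
Therefore $c_1+ic_2=0$, and then $c_3=0$. So $e^\perp$ is the horizontal plane, which contradicts $e\neq\pm e_3$.
\end{proof}

\subsection{The regular part of a magnetization}

We now remove the bubbles from a map with small torque. For $u$ small in $H^2(\R^2,e^\perp)$, let $n[u]:=u+\sqrt{1-|u|^2}\,e$. The map $\Phi(u):=\Pi\T(n[u])$ is smooth from a neighbourhood of $0$ in $H^2(\R^2,e^\perp)$ to $L^2(\R^2,e^\perp)$, and $\Phi(0)=0$. Its differential at $0$ is $u\mapsto e\times\Pi Lu$. This is an isomorphism, because the symbol of $\Pi L\Pi$ on $e^\perp$ is comparable to $1+|\xi|^2$. So $\Phi$ has a Lipschitz local inverse.

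Let $\eps_0\in(0,1)$ be small. For $m\in\M$ with $\norm{\T(m)}{2}\leq\eps_0$, we define the \emph{regular part}
\[
m^\flat:=n\big[\Phi^{-1}(\Pi\T(m))\big].
\]
It has degree zero and satisfies $\Pi\T(m^\flat)=\Pi\T(m)$. For every $n\in H^2_e$ with $\norm{n-e}{H^2}\leq\eps_0$, and in particular for $n=e$,
\begin{equation}\label{flat}
\norm{m^\flat-n}{H^2}\lesssim\norm{\T(m)-\T(n)}{2}.
\end{equation}
We measure the size of the cores of $m$ by
\[
\lambda(m):=|Z|^{1/2},\qquad Z:=\{x\in\R^2:|w(x)|>\eta\}.
\]
The constant $\eta\in(0,1/2)$ is fixed once and for all. It has to be small in~\eqref{R0} and in~\eqref{absorb} below, where its coefficient depends only on $L$ and $e$.

\begin{lem}\label{lem:flat}
If $\eta$ and $\eps_0$ are small enough, then every $m\in\M$ with $\norm{\T(m)}{2}\leq\eps_0$ satisfies
\[
\norm{m-m^\flat}{W^{1,4/3}}\lesssim\lambda(m)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $y=m-m^\flat$ and $v=m^\flat-e$. By definition, $\Pi(m\times Ly+y\times Lv)=0$. Since $\partial_jw\times\partial_jy=\partial_jv\times\partial_jy$, this reads
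\[
e\times Ly=\Pi\big(\partial_j(w\times\partial_jy)-w\times Ay-\partial_jv\times\partial_jy-y\times Lv\big).
\]
The constraints $|m|=|m^\flat|=1$ give $e\cdot y=-\frac12(w+v)\cdot y$ and $e\cdot\partial_jy=-w\cdot\partial_jy-y\cdot\partial_jv$. Hence
\[
(1-\Delta)(e\cdot y)=\partial_j(w\cdot\partial_jy)-\tfrac12w\cdot y+\partial_j(y\cdot\partial_jv)-\tfrac12v\cdot y .
\]
The two left-hand sides define a constant coefficient operator $L_0$, which is triangular for the splitting $\R e\oplus e^\perp$. By Mikhlin's theorem, it is an isomorphism from $W^{1,r}$ to $W^{-1,r}$ for $r\in\{4/3,2\}$.

In the four terms containing $w$, we write $w=w\one_{Z^c}+w\one_Z$. The system becomes $L_0y=R_0y+g$, where $g$ collects the terms with $w\one_Z$, and $R_0$ is a linear operator with coefficients $w\one_{Z^c}$ and $v$. For $r\in\{4/3,2\}$, we claim that
\begin{equation}\label{R0}
\norm{R_0}{W^{1,r}\to W^{-1,r}}\lesssim\eta+\norm{v}{H^2}\lesssim\eta+\eps_0 .
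\end{equation}
This is clear for the terms with $w\one_{Z^c}$ and for $v\cdot y$. For the others, we use $W^{1,r}\subset L^4$ and $\nabla v\in L^2\cap L^4$. They give $y\cdot\nabla v\in L^r$ and $y\times Lv\in L^{4/3}\subset W^{-1,r}$. Finally, $\partial_jv\times\partial_jy$ lies in $L^1\subset W^{-1,4/3}$ if $r=4/3$, and in $L^{4/3}\subset H^{-1}$ if $r=2$.

Next, $g\in H^{-1}$ and, by H\"older's inequality,
\[
\norm{g}{W^{-1,4/3}}\lesssim\norm{\one_Z(|y|+|\nabla y|+|Ay|)}{4/3}\lesssim|Z|^{1/4}\norm{y}{H^1}\lesssim\lambda(m)^{1/2}.
\]
By~\eqref{R0}, the series $\sum_{k\geq0}(L_0^{-1}R_0)^kL_0^{-1}g$ converges both in $H^1$ and in $W^{1,4/3}$. Its sum is $y$, by uniqueness in $H^1$. The estimate follows.
\end{proof}

\section{Control of the perturbation \texorpdfstring{$m-n$}{m-n}}\label{sec:control}

We compare $m\in\M$ with a background $n\in H^5_e$ close to $e$, by means of
\[
D(m,n):=\norm{\T(m)-\T(n)}{2},\qquad G(m,n):=\tfrac12\ps{L(m-n)}{m-n}-4\pi N .
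\]
We say that $(m,n)$ is \emph{$\eps$-admissible} if $m\in\M$, $F(m)\leq\eps$ and $\norm{n-e}{H^5}\leq\eps$.

\subsection{Size of the cores}

The point of the next estimate is that $D(m,n)$ may be much smaller than $\norm{n-e}{H^5}$.

\begin{prop}\label{prop:gap}
There exists $\eps_1>0$ such that every $\eps_1$-admissible pair satisfies $\lambda(m)\leq D(m,n)^8$.
\end{prop}

\begin{proof}
Otherwise, there is a sequence of pairs $(m_k,n_k)$ with
\[
F(m_k)\to0,\qquad \norm{n_k-e}{H^5}\to0,\qquad D(m_k,n_k)<\lambda_k^{1/8},
\]
where $\lambda_k=\lambda(m_k)>0$. By~\eqref{basic}, $\lambda_k\to0$, and hence $\norm{\T(m_k)}{2}\to0$. For large $k$, the regular part is thus defined and tends to $e$ in $H^2$.

We omit the index $k$ until Step 2, and write
\[
y=m-m^\flat,\quad v=m^\flat-e,\quad q=q(m),\quad q^\flat=q(m^\flat),\quad p=q-q^\flat .
\]
Interpolating between Lemma~\ref{lem:flat} and $\norm{y}{H^1}\lesssim1$, we have
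\begin{equation}\label{y16}
\norm{y}{16}\lesssim\norm{y}{W^{1,16/9}}\lesssim\lambda^{1/8}.
\end{equation}
By~\eqref{flat} and the embedding $H^1\subset L^{16}$,
\begin{equation}\label{qflat}
\norm{q^\flat-q(n)}{16}\lesssim\lambda^{1/8},\qquad\text{while }\norm{q(n)}{\infty}\to0 .
\end{equation}
Since $|y|\leq2$ and $|Z|=\lambda^2$, it follows that
\begin{equation}\label{yq}
\norm{|y|\,q^\flat}{16}+\norm{\one_Zq^\flat}{16}\lesssim\lambda^{1/8}.
\end{equation}

\emph{Step 1. We prove that $\norm{p}{16}\lesssim\lambda^{1/8}$.} This norm is finite, because $p\in H^1$. Subtracting the equations~\eqref{eqq} for $m$ and $m^\flat$, and the relations $m\cdot q=m^\flat\cdot q^\flat=0$, we get
\begin{equation}\label{eqp}
\begin{aligned}
\partial_1p-e\times\partial_2p&=\partial_2(w\times p+y\times q^\flat)+g,\\
e\cdot p&=-w\cdot p-y\cdot q^\flat,
\end{aligned}
\end{equation}
where $g=\tau(m)-\tau(m^\flat)-|q|^2m+|q^\flat|^2m^\flat$. The vector $\T(m)-\T(m^\flat)$ is parallel to $e$, and its scalar product with $m^\flat$ is $-y\cdot\T(m)$. As $e\cdot m^\flat\geq1/2$, its length is at most $2|y||\T(m)|$. In view of~\eqref{tau},
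\[
|g|\lesssim|y|\big(|\T(m)|+|Av|+|q^\flat|^2\big)+|Ay|+\big(|q|+|q^\flat|\big)|p| .
\]
Since $\frac9{16}=\frac12+\frac1{16}$ and $q,q^\flat\to0$ in $L^2$, we deduce from~\eqref{y16} that
\[
\norm{g}{16/9}\lesssim\lambda^{1/8}+o(1)\norm{p}{16}.
\]
The projection on $e^\perp$ of the first line of~\eqref{eqp} is a Cauchy-Riemann equation for $\Pi p$. We apply the Calder\'on-Zygmund and Hardy-Littlewood-Sobolev inequalities to it, and use the second line for $e\cdot p$. With~\eqref{yq}, this gives
\begin{equation}\label{absorb}
\norm{p}{16}\leq\big(C\eta+o(1)\big)\norm{p}{16}+C\norm{\one_Zp}{16}+O(\lambda^{1/8}),
\end{equation}
where $C$ is a numerical constant. We require that $C\eta\leq1/4$.

To handle the set $Z$, let $\varphi=\big||q|-|q^\flat|\big|$. Then $\varphi\leq|p|\leq\varphi+2|q^\flat|$, and $\norm{\nabla\varphi}{2}\lesssim1$ by~\eqref{qbound}. Therefore
\[
\norm{\one_Zp}{16}\leq|Z|^{1/32}\norm{\varphi}{32}+2\norm{\one_Zq^\flat}{16}\lesssim\lambda^{1/16}\norm{p}{16}^{1/2}+\lambda^{1/8}.
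\]
Inserting this in~\eqref{absorb} and using Young's inequality completes Step 1.

\emph{Step 2. Rescaling.} For points $x_k$ to be chosen, let $U_k$, $Y_k$ and $Q_k$ be the compositions of $m_k$, $y_k$ and $q(m_k)$ with $x\mapsto x_k+\lambda_kx$. Then $U_k-e-Y_k\to0$ uniformly and in $\dot H^1$. By Lemma~\ref{lem:flat} and scaling,
\[
\norm{Y_k}{4}+\norm{\nabla Y_k}{4/3}+\norm{\nabla Y_k}{2}\lesssim1 .
\]
Moreover, $|Y_k|\geq\eta/2$ on a set of measure one. The functions $(|Y_k|-\eta/4)_+$ are thus bounded in $H^1$ and bounded below in $L^4$. By~\eqref{lions}, we can choose $x_k$ so that their $L^2(\Ball(0,1))$ norms are bounded below.

Along a subsequence, $Y_k$ then converges almost everywhere, and weakly in the above norms, to some $Y\neq0$. The map $U=e+Y$ takes values in $\Sp^2$. Since $\norm{q(U_k)}{2}=\norm{q(m_k)}{2}\to0$, it satisfies $q(U)=0$.

By Step 1 and~\eqref{qflat}, $Q_k$ is the sum of a sequence bounded in $L^{16}(\R^2)$ and of a sequence tending to zero uniformly. We may assume that it converges weakly in $L^{16}_\loc$ to some $Q\in L^{16}(\R^2)$, and then $Q\cdot U=0$. By~\eqref{eqq} and~\eqref{tau},
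\[
\partial_1Q_k-\partial_2(U_k\times Q_k)=\delta P_{U_k}S(U_k-e)-\lambda_k|Q_k|^2U_k+f_k,
\]
with $\norm{f_k}{2}\leq\norm{\T(m_k)}{2}+\norm{Bw_k}{2}\to0$. As $S(U_k-e)\rightharpoonup SY$ in $L^2$, we can pass to the limit and obtain~\eqref{limit}. This contradicts Lemma~\ref{lem:liouville}.
\end{proof}

We decrease $\eps_1\leq\eps_0$ so that~\eqref{qbound} applies when $F(m)\leq\eps_1$, and so that $\norm{\T(n)}{2}\leq\eps_0/2$ when $\norm{n-e}{H^5}\leq\eps_1$. If $(m,n)$ is $\eps_1$-admissible and $D=D(m,n)\leq\eps_0/2$, then $m^\flat$ is defined, and
\begin{equation}\label{split}
\norm{m-m^\flat}{W^{1,4/3}}\lesssim D^4,\qquad \norm{m^\flat-n}{H^2}\lesssim D .
\end{equation}

\subsection{The relative energy}

\begin{lem}\label{lem:G}
Let $(m,n)$ be $\eps_1$-admissible, $z=m-n$ and $D=D(m,n)$. Then
\begin{gather}
\norm{z}{2}^2+\int_{\R^2}|z|\big(|\nabla z|+|Az|\big)\lesssim D^2,\label{lower}\\
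-G(m,n)\lesssim\min\big(D^4,F(m)^{1/2}\big).\label{Glow}
\end{gather}
Moreover, there are constants $\mu_*>0$ and $C_1\geq1$, independent of the pair, with the following property. If $D\leq\mu$ and $0<\mu\leq\mu_*$, there exists $n'\in H^5_e$ such that
\begin{equation}\label{new}
\norm{n'-n}{H^5}\leq C_1\mu^{1/4},\qquad G(m,n')\leq C_1\mu^{5/2}.
\end{equation}
\end{lem}

\begin{proof}
Expanding the square and using~\eqref{basic}, we have
\[
-G(m,n)\leq\ps{w}{L(n-e)}\lesssim F(m)^{1/2}.
\]
If $D>\eps_0/2$, the rest of~\eqref{lower} and~\eqref{Glow} follows from $\norm{z}{H^1}\lesssim1$ and $G\geq-4\pi N$. We therefore assume $D\leq\eps_0/2$. By~\eqref{split}, $z$ is of size $O(D)$ in $L^2\cap L^4$, while $\nabla z$ and $Az$ are of size $O(D)$ in $L^2+L^{4/3}$. This proves~\eqref{lower}.

We use again the notation $y,v,q,q^\flat,p$ of the previous proof. Applying~\eqref{bogo} to $m$ and to $m^\flat$, we compute
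\begin{align*}
G(m,m^\flat)&=F(m)-E(m^\flat)-\ps{y}{Lv}\\
&=\tfrac12\ps{p}{q+q^\flat}+\tfrac12\ps{y}{A(w+v)}-\ps{y}{Lv}.
\end{align*}
Here $\norm{y}{2}\lesssim D^4$. Since $p=\partial_1y+m\times\partial_2y+y\times\partial_2v$, we also have $\norm{p}{4/3}\lesssim D^4$, while $\norm{q+q^\flat}{4}\lesssim1$ by~\eqref{qbound}. So $|G(m,m^\flat)|\lesssim D^4$. For any $n'\in H^2_e$ with $\norm{n'-e}{H^2}\leq1$, we expand $m-n'=y+(m^\flat-n')$ and find
\begin{equation}\label{Gexp}
\Big|G(m,n')-\tfrac12\ps{L(m^\flat-n')}{m^\flat-n'}\Big|\lesssim D^4 .
\end{equation}
The choice $n'=n$ completes the proof of~\eqref{Glow}.

Finally, let $u=\Pi n$ and $u^\flat=\Pi m^\flat$, so that $\norm{u^\flat-u}{H^2}\lesssim\mu$. Let $u'-u$ be the projection of $u^\flat-u$ on the frequencies $|\xi|\leq\mu^{-1/4}$. Then
\[
\norm{u'-u}{H^5}\lesssim\mu^{1/4},\qquad \norm{u^\flat-u'}{H^1}\lesssim\mu^{5/4}.
\]
The map $u\mapsto n[u]$ is Lipschitz on a small ball of $H^5$. It is also Lipschitz for the $H^1$ distance on a small ball of $H^2$. Hence $n'=n[u']$ satisfies~\eqref{new}, by~\eqref{Gexp}.
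\end{proof}

\subsection{Dissipation term}

\begin{lem}\label{lem:diss}
There exists $\eps_2\in(0,\eps_1]$ with the following property. If $m$ and $n$ solve~\eqref{llg} and form an $\eps_2$-admissible pair on a time interval, then on this interval
\[
\frac{d}{dt}G(m,n)\leq-\frac\alpha2D(m,n)^2 .
\]
\end{lem}

\begin{proof}
Let $z=m-n$ and $H=L(n-e)$. We have
\begin{equation}\label{Tdiff}
\T(m)-\T(n)=m\times Lz+z\times H,
\end{equation}
and $\partial_tn=n\times\sigma$ with $\sigma=\beta H+\alpha n\times H$. By the Sobolev embedding, $\norm{H}{\infty}+\norm{\sigma}{W^{1,\infty}}\lesssim\eps_2$. Subtracting the two equations, we obtain
\[
\partial_tz=\beta\,m\times Lz+\alpha\,m\times(m\times Lz)+z\times\sigma+\rho,\qquad|\rho|\lesssim\eps_2|z| .
\]
We have singled out $z\times\sigma$ because
\[
m\cdot\partial_tz=-m\cdot(n\times\sigma)=m\cdot(z\times\sigma).
\]
Thus $\rho$ is orthogonal to $m$, and $|Lz\cdot\rho|\leq|m\times Lz||\rho|$. As for $z\times\sigma$, the term which is quadratic in $\nabla z$ cancels:
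\[
\ps{Lz}{z\times\sigma}=\ps{\partial_jz}{z\times\partial_j\sigma}+\ps{Az}{z\times\sigma}.
\]
By~\eqref{lower}, we conclude that
\[
\frac{d}{dt}G=\ps{Lz}{\partial_tz}\leq-\alpha\norm{m\times Lz}{2}^2+C\eps_2\big(\norm{m\times Lz}{2}D+D^2\big).
\]
By~\eqref{Tdiff} and~\eqref{lower}, $\big|\norm{m\times Lz}{2}-D\big|\lesssim\eps_2D$. It remains to take $\eps_2$ small.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

We first prove Theorem~\ref{thm:small}. We then show that any global solution below the threshold enters its range of application, and we describe the singular time.

\subsection{Iteration for almost minimizing data}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $N\geq1$ and $F_0=F(m_0)\leq\eps_*$, where $\eps_*\leq\eps_2$ is small. By~\eqref{basic}, $F_0>0$. We set
\[
\mu_j=2^{-j}F_0^{2/5},\qquad \ell_j=\mu_j^{1/4},
\]
so that $\ell_0=F_0^{1/10}$ and $\sum_{j\geq0}\ell_j\leq7\ell_0$. We may assume that $8\ell_0\leq1$ and $\mu_0\leq\mu_*$. Suppose, for a contradiction, that $\Tm>8\ell_0$.

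We construct non-decreasing times $t_j\leq\sum_{i<j}\ell_i$ and maps $n_j\in H^5_e$ such that
\begin{equation}\label{induction}
\norm{n_j-e}{H^5}\leq C_1\exp(C_0t_j)\sum_{i=1}^j\ell_i,\qquad G(m(t_j),n_j)\leq C_1\mu_j^{5/2},
\end{equation}
and such that $\lambda(m(t_j))\leq\mu_j^8$ for $j\geq1$. We start from $t_0=0$ and $n_0=e$, for which $G(m_0,e)=F_0=\mu_0^{5/2}$.

Given $t_j$ and $n_j$, let $n$ be the solution of~\eqref{llg} with $n(t_j)=n_j$. By~\eqref{smalldata}, it exists on $[t_j,8\ell_0]$, and satisfies there
\[
\norm{n(t)-e}{H^5}\leq C_1\exp(C_0t)\sum_{i=1}^j\ell_i\leq7C_1\exp(C_0)\,\ell_0\leq\min(c_0,\eps_2).
\]
So Lemma~\ref{lem:diss} applies to $G(t)=G(m(t),n(t))$ and $D(t)=D(m(t),n(t))$.

We claim that $G\geq0$ on $[t_j,7\ell_0]$. If not, $G<0$ on $[7\ell_0,8\ell_0]$ by monotonicity. On this interval, \eqref{Glow} gives
\[
\frac{d}{dt}(-G)\geq\frac\alpha2D^2\gtrsim(-G)^{1/2}.
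\]
Hence $-G(8\ell_0)\gtrsim\ell_0^2=F_0^{1/5}$. But $-G\lesssim F_0^{1/2}$ by~\eqref{Glow}, which is a contradiction for small $\eps_*$.

Since $t_j+\ell_j\leq7\ell_0$, the claim yields
\[
\frac\alpha2\int_{t_j}^{t_j+\ell_j}D^2\,dt\leq G(t_j)\leq C_1\mu_j^{5/2}.
\]
There is thus a time $t_{j+1}\in[t_j,t_j+\ell_j]$ at which
\[
D(t_{j+1})^2\leq\frac{2C_1}{\alpha}\mu_j^{9/4}\leq\mu_{j+1}^2,
\]
provided $8C_1\ell_0\leq\alpha$. Proposition~\ref{prop:gap} gives $\lambda(m(t_{j+1}))\leq\mu_{j+1}^8$. Applying~\eqref{new} to $(m(t_{j+1}),n(t_{j+1}))$ with $\mu=\mu_{j+1}$, we obtain a map $n_{j+1}$ satisfying~\eqref{induction}. None of the smallness conditions on $\eps_*$ depends on $j$, so the induction is complete.

The times $t_j$ converge to some $t_\infty\leq7\ell_0<\Tm$. Hence $m(t_j)\to m(t_\infty)$ uniformly. As $m(t_\infty)$ has non-zero degree, it takes the value $-e$, and the set $\{|m(t_\infty)-e|>1\}$ has positive measure. This contradicts $\lambda(m(t_j))\to0$.
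\end{proof}

\subsection{Global solutions}

We recall the energy identity of Qing~\cite{Qing} and Ding and Tian~\cite{DT}, see also~\cite{Wang}. Let $u_k$ be $H^2$ maps from an open disc to $\Sp^2$, with $\nabla u_k\rightharpoonup0$ in $L^2$ and $\tau(u_k)$ bounded in $L^2$. Along a subsequence, all the energy in the interior is carried by finitely many rescaled harmonic spheres. A harmonic sphere of degree $d$ has energy $4\pi|d|$. Hence there are points $a_i$, not necessarily distinct, and integers $d_i\neq0$, such that
\[
\tfrac12|\nabla u_k|^2dx\rightharpoonup4\pi\sum_i|d_i|\,\delta_{a_i},\qquad \omega(u_k)\,dx\rightharpoonup4\pi\sum_id_i\,\delta_{a_i}
\]
as measures on the open disc. Since $\frac12|q|^2=\frac12|\nabla u|^2-\omega$, a negative $d_i$ contributes at least $8\pi$ to the limit of $\frac12\int|q(u_k)|^2$. We record the consequence.

\begin{lem}\label{lem:identity}
In this situation, assume that $\limsup\frac12\int|q(u_k)|^2<8\pi$. Then $q(u_k)\to0$ in $L^2_\loc$, and every weak limit of $\frac12|\nabla u_k|^2dx$ is a finite sum of Dirac masses whose weights are multiples of $4\pi$.
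\end{lem}

From now on, $m$ is the solution with data $m_0\in\M$. By~\eqref{diss} and Lemma~\ref{lem:derrick}, either $m\equiv e$ or the energy decreases strictly at $t=0$. In both cases,
\begin{equation}\label{strict}
\sup_{t\geq t'}\tfrac12\norm{q(m(t))}{2}^2\leq F(m(t'))<8\pi\quad\text{for every }t'\in(0,\Tm).
\end{equation}

\begin{lem}\label{lem:global}
If $\Tm=\infty$, then $F(m(t))\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
By~\eqref{diss}, there are times $t_k\to\infty$ such that $m_k=m(t_k)$ satisfies $\norm{\T(m_k)}{2}\to0$. For any points $x_k$, Lemma~\ref{lem:derrick} applies to every weak $H^1$ limit of $m_k(\cdot+x_k)$. Therefore $w_k(\cdot+x_k)\rightharpoonup0$ in $H^1$. By Rellich's theorem and~\eqref{lions}, $w_k\to0$ in $L^4$, and so $\lambda(m_k)\to0$. Lemma~\ref{lem:flat} and~\eqref{flat} now give
\begin{equation}\label{vanish}
w_k\to0\ \text{in }L^2,\qquad\nabla m_k\to0\ \text{in }L^{4/3}+L^2 .
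\end{equation}
In particular $\ps{Aw_k}{w_k}\to0$.

Let $q_k=q(m_k)$. The tensions $\tau(m_k)$ are bounded in $L^2$ by~\eqref{tau}. In view of~\eqref{strict}, Lemma~\ref{lem:identity} applies to arbitrary translates of $m_k$, and shows that $\sup_x\norm{q_k}{L^2(\Ball(x,1))}\to0$. By~\eqref{lions} and~\eqref{bochner},
\[
\norm{q_k}{4}^4\leq o(1)\big(1+\norm{q_k}{4}^4\big).
\]
Hence $q_k$ is bounded in $L^2\cap L^4$, and $\norm{q_k}{2}^2\lesssim\int|q_k||\nabla m_k|\to0$ by~\eqref{vanish}. By~\eqref{bogo}, $F(m_k)\to0$, and we conclude by monotonicity.
\end{proof}

\subsection{The singular time}

The next lemma follows the usual analysis of two-dimensional singularities~\cite{Struwe,Harpes,Top2}. The nonlocal term only acts as a force which is bounded in $L^2$.

\begin{lem}\label{lem:singular}
If $T=\Tm<\infty$, then $m(t)$ converges in $L^2$ and weakly in $H^1$ to some $m_*\in H^1_e$. There is an integer $1\leq k\leq N$ such that $\deg m_*=N-k$ and $E(m(t))\to E(m_*)+4\pi k$.
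\end{lem}

\begin{proof}
By~\eqref{diss} and~\eqref{tau}, $\partial_tm$ and $\tau(m)$ belong to $L^2((0,T)\times\R^2)$. This gives the limit $m_*$. By interpolation, $\ps{Aw}{w}$ converges to its value at $m_*$. For a bounded Lipschitz function $\varphi$,
\[
\frac{d}{dt}\int\frac\varphi2|\nabla m|^2=-\int\big(\varphi\,\tau(m)+\nabla\varphi\cdot\nabla m\big)\cdot\partial_tm .
\]
It follows that the measures $\nu_t=\frac12|\nabla m(t)|^2dx$ are tight and converge to a measure $\nu$, with
\begin{equation}\label{local}
\Big|\int\varphi\,d\nu_t-\int\varphi\,d\nu\Big|\leq o(1)\big(\norm{\varphi}{\infty}+\sqrt{T-t}\,\norm{\nabla\varphi}{\infty}\big)
\end{equation}
as $t\to T$, uniformly in $\varphi$.

Let $\Sigma$ be the finite set of points $a$ where $\nu(\{a\})$ exceeds a small numerical constant. If $a\notin\Sigma$, the energy in a small disc around $a$ is small for all $t$ close to $T$. For a cut-off function $\varphi$ supported in this disc, the embedding $W^{1,1}\subset L^2$ gives
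\[
\int\varphi^2|\nabla m|^4\lesssim\int_{\operatorname{supp}\varphi}|\nabla m|^2\,\int\big(\varphi^2|\nabla^2m|^2+|\nabla\varphi|^2|\nabla m|^2\big).
\]
As $|\Delta m|^2=|\tau(m)|^2+|\nabla m|^4$, we deduce that $\int\varphi^2|\nabla^2m|^2\leq C_\varphi(1+\norm{\tau(m)}{2}^2)$. Near $a$, the map $m$ thus belongs to $L^2_tH^2_x\cap H^1_tL^2_x$, and is continuous in $H^1$ up to time $T$. Consequently, $m(t)\to m_*$ in $H^1$ outside any neighbourhood of $\Sigma$, and
\begin{equation}\label{nu}
\nu=\tfrac12|\nabla m_*|^2dx+\sum_{a\in\Sigma}\nu(\{a\})\,\delta_a .
\end{equation}

Suppose that $\Sigma$ is empty. Given $\theta>0$, there is then $t'<T$ such that $\norm{\nabla m(t)-\nabla m(t')}{2}\leq\theta$ for $t\geq t'$. For these times,
\[
\norm{\nabla m}{4}^4\lesssim\theta^2\norm{\Delta m}{2}^2+C_{t'}=\theta^2\big(\norm{\tau(m)}{2}^2+\norm{\nabla m}{4}^4\big)+C_{t'} .
\]
For small $\theta$, we find $\int_0^T\norm{\nabla m}{4}^4dt<\infty$, which contradicts Theorem~\ref{thm:lwp}. So $\Sigma\neq\emptyset$.

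Choose times $t_l\to T$ such that $r_l\norm{\tau(m(t_l))}{2}\to0$, where $r_l=\sqrt{T-t_l}$. For $a\in\Sigma$, let $u_l(x)=m(t_l,a+r_lx)$. Then $\tau(u_l)\to0$ in $L^2$, and~\eqref{local} shows that $\frac12|\nabla u_l|^2dx\rightharpoonup\nu(\{a\})\delta_0$. By~\eqref{strict} and Lemma~\ref{lem:identity}, $\nu(\{a\})=4\pi k_a$ for some integer $k_a\geq1$, and $\int_{\Ball(a,r_l)}\omega(m(t_l))\to4\pi k_a$. By~\eqref{nu}, the energy of $m(t_l)$ in $\Ball(a,r)\setminus\Ball(a,r_l)$ tends to zero when $l\to\infty$ and then $r\to0$. With $k=\sum_ak_a\geq1$, we obtain
\[
N=\deg m_*+k,\qquad \lim_{t\to T}E(m(t))=E(m_*)+4\pi k .
\]
Finally, by weak lower semicontinuity, $-8\pi\deg m_*\leq\frac12\norm{q(m_*)}{2}^2<8\pi$. The integer $N-k$ is therefore non-negative.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $N\geq1$. If the solution were global, Lemma~\ref{lem:global} would give a time at which $F(m(t))\leq\eps_*$. Theorem~\ref{thm:small}, applied from that time, gives a contradiction. So $\Tm<\infty$, and Lemma~\ref{lem:singular} completes the proof of (1).

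Let $N=0$. There is no integer $1\leq k\leq0$, so $\Tm=\infty$ by Lemma~\ref{lem:singular}. Then $E(m(t))\to0$ by Lemma~\ref{lem:global}, and $m(t)\to e$ in $H^1$ by Lemma~\ref{lem:mass}.
\qed

\appendix

\section{Proof of the local well-posedness result}\label{app}

We use the standard energy method, see for instance~\cite{Melcher}. The $L^4$ criterion appears in~\cite{CH} for $A=0$. For sphere-valued maps, \eqref{llg} is equivalent to
\[
\partial_tw=\mathcal N(w):=\alpha\Delta w-\beta\,\partial_j(m\times\partial_jw)+\alpha|\nabla w|^2m+\Gamma(m)Aw,
\]
where $\Gamma(m)X=\beta m\times X+\alpha m\times(m\times X)$. We first consider this equation without the constraint. For integers $2\leq s\leq5$ and $|\gamma|\leq s$, the Gagliardo-Nirenberg inequalities and the $L^r$ bounds for the Riesz transforms give
\begin{align*}
\norm{\partial^\gamma(m\times\partial_jw)-m\times\partial^\gamma\partial_jw}{2}&\leq C\norm{\nabla w}{\infty}\norm{w}{H^s},\\
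\norm{|\nabla w|^2m}{H^s}&\leq C\norm{\nabla w}{\infty}\norm{\nabla w}{H^s}+C\norm{\nabla w}{\infty}^2\norm{w}{H^s},\\
\norm{\Gamma(m)Aw}{H^{s-1}}&\leq C\norm{w}{H^s},
\end{align*}
where $C$ depends on $\norm{w}{\infty}$. Since $(m\times\partial^\gamma\partial_jw)\cdot\partial^\gamma\partial_jw=0$, it follows that
\begin{equation}\label{apriori}
\ps{\mathcal N(w)}{w}_{H^5}\leq-\frac\alpha2\norm{\nabla w}{H^5}^2+C\big(1+\norm{\nabla w}{\infty}^2\big)\norm{w}{H^5}^2 .
\end{equation}

We project the equation and the data on the frequencies $|\xi|\leq k$. By~\eqref{apriori}, the solutions of these ordinary differential equations are bounded in $L^\infty_tH^5\cap L^2_tH^6$, on a time interval which depends only on $\norm{w(0)}{H^5}$. Their time derivatives are bounded in $L^2_tH^4$. By local compactness, a subsequence converges to a solution, which lies in $C_tH^5\cap C^1_tH^3$. Uniqueness follows from an $L^2$ estimate on the difference of two solutions, with the same cancellation. The function $\phi=|m|^2-1$ solves $\partial_t\phi=\alpha\Delta\phi+2\alpha|\nabla m|^2\phi$ with zero data, so that $|m|=1$.

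The degree is conserved by continuity, and~\eqref{diss} follows by pairing~\eqref{llg} with $Lw$. Estimate~\eqref{smalldata} follows from~\eqref{apriori}, applied as long as $\norm{w}{H^5}\leq1$.

Finally, we pair the gradient of the equation with $\nabla\Delta m$. Using $|\nabla m|^2\leq|\Delta m|$ and the above bound on $\Gamma(m)Aw$ with $s=2$, we get
\[
\frac12\frac{d}{dt}\norm{\Delta m}{2}^2+\alpha\norm{\nabla\Delta m}{2}^2\lesssim\big(\norm{\nabla m}{4}\norm{\nabla^2m}{4}+\norm{w}{H^2}\big)\norm{\nabla\Delta m}{2}.
\]
By the Gagliardo-Nirenberg and Young inequalities,
\[
\frac{d}{dt}\norm{\Delta m}{2}^2+\alpha\norm{\nabla\Delta m}{2}^2\lesssim\big(1+\norm{\nabla m}{4}^4\big)\norm{w}{H^2}^2 .
\]
The $H^1$ norm of $w$ is bounded, by~\eqref{diss} and Lemma~\ref{lem:mass}. If $\Tm$ and $\int_0^{\Tm}\norm{\nabla m}{4}^4dt$ were both finite, Gronwall's lemma would give $w\in L^2_tH^3$, and hence $\nabla w\in L^2_tL^\infty$. By~\eqref{apriori}, $w$ would be bounded in $H^5$, and the solution would extend beyond $\Tm$. This proves Theorem~\ref{thm:lwp}.
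\qed

\end{document}
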